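\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,booktabs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\mmisr}{\textsc{MMISR}}
\newcommand{\mis}{\textsc{MIS}}
\newcommand{\iini}{I_{\mathrm{ini}}}
\newcommand{\itar}{I_{\mathrm{tar}}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{A Deterministic $n/2^{\Omega(\sqrt{\log n})}$-Approximation for\\ MaxMin Independent Set Reconfiguration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
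\textsc{MaxMin Independent Set Reconfiguration} asks to turn one independent set of an $n$-vertex graph into another by additions and removals of vertices, keeping the smallest intermediate independent set as large as possible.
Hoang, Ohsaka, Saito, and Tamura approximated it within a factor of $n/\log n$.
Firstly, we give a deterministic polynomial-time algorithm with factor $n/2^{(1-\eps)\sqrt{\log n}}$ for every fixed $\eps>0$.
Secondly, the subroutine behind this algorithm approximates \textsc{Maximum Independent Set} within $n/2^{(2-\eps)\sqrt{\log n}}$ in deterministic polynomial time, improving on Lovett's quasi-polynomial-time factor $n/2^{\Omega((\log n)^{1/3})}$.
Lastly, we give a black-box reduction from the reconfiguration problem to \textsc{Maximum Independent Set}.
It shows that, for every $a\in(0,1)$, one of the two problems has a randomised polynomial-time $n/2^{\Omega((\log n)^a)}$-factor approximation if and only if the other does.
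\end{abstract}

\section{Introduction}\label{sec:intro}

In combinatorial reconfiguration, we are given two solutions of a problem and must pass from one to the other by small changes that never leave the set of solutions.
A standard example is \textsc{Independent Set Reconfiguration} under the Token Addition/Removal rule.
Here, a step inserts or deletes a vertex, and the current set has to remain independent and above a given size.
Deciding whether such a transformation exists is $\mathsf{PSPACE}$-complete~\cite{HD05,Ito11}.

We study its optimisation version, \textsc{MaxMin Independent Set Reconfiguration} (\mmisr)~\cite{Ito11}, in which the size threshold is to be maximised.
On $n$-vertex graphs, it is $\mathsf{NP}$-hard to approximate within $n^{1-\eps}$~\cite{Ito11,Has99,Zuc07} and $\mathsf{PSPACE}$-hard to approximate within $n^{\Omega(1)}$~\cite{HO24}.
The question is therefore how much can be saved over the trivial factor $n$.
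Hoang, Ohsaka, Saito, and Tamura~\cite[Theorem~4.1]{HOST26} obtained the factor $n/\log n$, and we know of no later improvement.
They also asked whether algorithms for \textsc{Maximum Independent Set} (\mis) can be used to do better.
The difficulty is that such an algorithm returns an independent set of its own choosing, which need not be reachable from either input set.

\subsection{Contributions}

Table~\ref{tab:results} compares our algorithms with earlier ones.

\begin{table}[ht]
\centering
\caption{Deterministic approximation algorithms on $n$-vertex graphs. Here, $\eps>0$ is any constant.}
\label{tab:results}
\smallskip
\begin{tabular}{cccc}
\toprule
Problem & Factor & Run time & Reference\\
\midrule
\mmisr & $n/\log n$ & $n^{O(1)}$ & \cite{HOST26}\\
\mmisr & $n/2^{(1-\eps)\sqrt{\log n}}$ & $n^{O(1)}$ & Theorem~\ref{thm:main}\\
\midrule
\mis & $O(n(\log\log n)^2/(\log n)^3)$ & $n^{O(1)}$ & \cite{Fei04}\\
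\mis & $n/2^{\Omega((\log n)^{1/3})}$ & $n^{O((\log n)^{1/3})}$ & \cite{Lov26}\\
\mis & $n/2^{(2-\eps)\sqrt{\log n}}$ & $n^{O(1)}$ & Corollary~\ref{cor:mis}\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Approximation algorithms.}
Our main result is a deterministic polynomial-time algorithm for \mmisr{} on general graphs with approximation factor $n/2^{(1-\eps)\sqrt{\log n}}$ (Theorem~\ref{thm:main}).
The saving over the trivial factor thus exceeds every power of $\log n$.
The algorithm does better when the optimum is large: if it is at least $n/K$, where $2\le K\le 2^{\sqrt{\log n}}$, then we find a sequence of value $n^{\Omega(1/\log K)}$ (Theorem~\ref{thm:tradeoff}).

The main subroutine finds a large set of vertices with few edges in any graph that has a large independent set (Theorem~\ref{thm:sparse}).
It builds on a density-increment argument of Lovett~\cite{Lov26}.
Its main new ingredient is a deterministic way of making a sequence of adaptive random choices with polynomial overhead.

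\paragraph{Equivalence with \mis.}
We answer the question of Hoang et al.\ by a randomised black-box reduction.
Any $(n/f(n))$-factor approximation for \mis{} gives an approximation for \mmisr{} whose saving is $\Omega\bigl((f(\lfloor n^{1/5}\rfloor)/\log n)^{1/3}\bigr)$ (Theorem~\ref{thm:blackbox}).
Together with the known reduction in the other direction, this shows that the same exponents $a$ are attainable for both problems in a factor of the form $n/2^{\Omega((\log n)^a)}$ (Corollary~\ref{cor:equiv}).

\paragraph{Discussions.}
We do not prove a matching hardness result.
Khot and Ponnuswami~\cite{KP06} showed that, for every $\gamma>0$, \mis{} has no polynomial-time $n/2^{(\log n)^{3/4+\gamma}}$-factor approximation unless $\mathsf{NP}\subseteq\mathsf{BPTIME}(2^{(\log n)^{O(1)}})$.
Under this assumption, the best exponent for \mmisr{} lies between $1/2$ and $3/4$.
By Corollary~\ref{cor:equiv}, determining it for randomised algorithms is exactly the corresponding question for \mis.
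We also leave open whether the constant $1-\eps$ for \mmisr{} can be raised to the constant $2-\eps$ that we obtain for \mis.

\subsection{Organisation}
Section~\ref{sec:related} discusses related work, Section~\ref{sec:prelims} fixes the notation, and Section~\ref{sec:overview} outlines the proofs.
Section~\ref{sec:main} derives the approximation algorithm from the subroutine for sparse sets, which is constructed in Section~\ref{sec:sparse}.
Section~\ref{sec:blackbox} contains the black-box reduction.

\subsection{Related work}\label{sec:related}

\paragraph{Approximability of \mis.}
The work closest to Section~\ref{sec:sparse} is that of Lovett~\cite{Lov26}.
Given an $N$-vertex graph with an independent set of size $N/K$, he finds a set of $2^{-O(\log^2K\log q)}N$ vertices with edge density at most $1/q$ in time $N^{O(\log K)}$.
He repeatedly conditions a solution of the Lasserre relaxation on one vertex, and uses odd entrywise powers of a correlation matrix to show that this raises many marginals.
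That argument draws on Kelley and Meka~\cite{KM23} and Kelley, Lovett, and Meka~\cite{KLM24}.
The plan of passing through a sparse set and the odd-power argument in Lemma~\ref{lem:matrix} are taken from~\cite{Lov26}.
We save a factor of $\log K$ in the exponent of the size bound by allowing increments of varying size.
We also replace the Lasserre relaxation by the relaxation method for linear inequalities~\cite{Agm54,MS54}, and we avoid enumerating all tuples of vertices.

\paragraph{Balanced bicliques.}
Approximating \mmisr{} on bipartite graphs is at least as hard, up to a constant factor, as approximating \textsc{Maximum Balanced Biclique}~\cite[Section~6.3]{HOST26}.
For the latter problem, Manurangsi~\cite{Man26} gave a randomised $O(n(\log\log n/\log n)^3)$-factor approximation.
Our use of pairs of vertices to keep two sides balanced follows the approach of Chalermsook, Jiamjitrak, and Orgo~\cite{CJO20} to that problem.

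\paragraph{Adaptive sampling.}
Saving random bits over adaptively chosen sampling tasks was studied by Impagliazzo and Zuckerman~\cite{IZ89} and by Hoza and Klivans~\cite{HK18}.
Our construction differs in that it inspects the tasks, and it relies on their being polynomials of degree two in one unknown set.
Its windows of doubling length are reminiscent of the tree codes of Evans, Klugerman, and Schulman.

\section{Preliminaries}\label{sec:prelims}

Logarithms are binary unless a base is shown.
Constants hidden by asymptotic notation may depend on $\eps$.
Graphs are simple, and $\alpha(G)$ is the independence number of $G$.
The \emph{density} of a set $C$ in a nonempty set $U$ is $|C\cap U|/|U|$.
The \emph{edge density} of a nonempty vertex set $A$ is the probability that two independent uniform vertices of $A$ are adjacent.
For a distribution $\mu$, we write $\mu(\phi)$ for the mean of a function $\phi$ and $\mu(W)$ for the probability of a set $W$.

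\paragraph{Reconfiguration sequences.}
As in~\cite{HOST26}, a \emph{reconfiguration sequence} is a sequence $\mathscr S$ of independent sets in which any two consecutive sets are comparable under inclusion.
Its \emph{value} $\val(\mathscr S)$ is the size of its smallest set.
It can be refined, without changing the value, so that each step adds or removes one vertex.
An instance of \mmisr{} consists of an $n$-vertex graph $G$ and independent sets $\iini$ and $\itar$.
We write $\opt$ for the largest value of a reconfiguration sequence from $\iini$ to $\itar$.

If $S\cup S'$ is independent, then $(S,S\cup S',S')$ is a reconfiguration sequence of value $\min\{|S|,|S'|\}$.
Like the $\gamma$-sequences of~\cite{HOST26}, our sequences consist of such transitions.

\begin{observation}\label{obs:one}
A reconfiguration sequence from $\iini$ to $\itar$ of value at least $\min\{1,\opt\}$ can be found in polynomial time.
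\end{observation}
\begin{proof}
If $\opt\ge1$, choose a vertex from each set of an optimal sequence.
Consecutive choices are equal or non-adjacent, so the complement of $G$ has a path from $\iini$ to $\itar$.
Any such path $v_1,\dots,v_p$ gives the sequence $(\iini,\{v_1\},\{v_1,v_2\},\{v_2\},\dots,\{v_p\},\itar)$.
If there is no such path, we output $(\iini,\emptyset,\itar)$.
\end{proof}

\paragraph{Positive semidefinite matrices.}
By the Schur product theorem, the entrywise $k$-th power of a positive semidefinite matrix is positive semidefinite for every integer $k\ge1$.
Given a rational symmetric matrix $X$, Gaussian elimination decides in polynomial time whether $X$ is positive semidefinite, and if not, it finds a rational vector $z$ with $z^{\top}Xz<0$; see~\cite{GLS88}.

\section{Technical overview}\label{sec:overview}

\paragraph{From sparse sets to reconfiguration.}
Suppose that $\opt\ge n/K$ and that we aim for value $t$.
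We grow a family of disjoint \emph{cells} of at least $\sqrt n$ vertices each.
Every cell has no edge to some independent set of size at least $t$ that we have already reached, so every independent $t$-subset of a cell is reachable too.
If no cell contains $t$ vertices of $\itar$, then an optimal sequence starts inside the union of the cells and ends mostly outside it.
One of its sets is therefore dense both in some cell $W$ and in the set $Z$ of uncovered vertices.
A large sparse set in a graph on $W\times Z$ then yields a new cell.
The length of the optimal sequence plays no role.

\paragraph{One density increment.}
Let $C$ be an unknown independent set of density at least $1/K$ in a set $U$.
We either find a large subset of $U$ with edge density at most $1/q$, or compute a short list of \emph{rules}.
A rule assigns a subset of $U$ to each \emph{pivot} $v\in U$.
For some rule and a noticeable fraction of the pivots, $C$ is denser in this subset than in $U$.
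The subset is smaller by a factor of about $q$ for each doubling of the density.
After $O(\log K)$ rounds, we must therefore have found a sparse set of relative size about $q^{-\log K}$.

\paragraph{Choosing the pivots.}
Trying every pivot in every round takes time $N^{O(\log K)}$ on $N$ vertices.
We can only afford a \emph{pool} of $\mathrm{poly}(K,q,\log N)$ pivots per constant-factor increment, and $C$ may avoid any given pool.
However, the quality of a pool is a polynomial of degree two in the indicator vector of $C$, with known coefficients.
If many nodes of the search tree choose their pools together, we can thus ensure that, for every $C$, most of the pools are accurate.

This is not yet enough, since the nodes in which $C$ is dense form an exponentially small fraction of their level.
We therefore obtain the pool of a node by repeated subsampling, at its ancestors at distances $\dots,8,4,2,1$.
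The sample at distance $g$ has size exponential in $g$, and it fails for an exponentially small fraction of the nodes below the ancestor at distance $2g$.
This is small enough for a path of successful increments to avoid all failures.

\section{Approximation algorithm for general graphs}\label{sec:main}

In this section, we prove the following.

\begin{theorem}\label{thm:main}
For every fixed $\eps\in(0,1)$, there is a deterministic polynomial-time algorithm that, given an instance of \mmisr{} on $n$ vertices, outputs a reconfiguration sequence $\mathscr S$ from $\iini$ to $\itar$ with
\[
\val(\mathscr S)\ge\frac{2^{(1-\eps)\sqrt{\log n}}}{n}\cdot\opt .
\]
\end{theorem}

It is a consequence of a more precise trade-off.

\begin{theorem}\label{thm:tradeoff}
For every fixed $\eps\in(0,1)$, there are an integer $c_0\ge2$ and a deterministic algorithm with the following properties.
Given an instance of \mmisr{} and integers $K,t\ge c_0$, it outputs a reconfiguration sequence from $\iini$ to $\itar$ in time $n^{O(1)}(Kt)^{O(\log K)}$.
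If $\opt\ge n/K$ and $(4+\eps)\log K\log t\le\log n$, then this sequence has value at least $t$.
\end{theorem}

Fix positive integers $K$ and $t$.
A pair $(W,Z)$ of disjoint vertex sets is \emph{admissible} if $|W|\ge\sqrt n$, $|Z|\ge n/(3K)$, and some independent set has density at least $1/(3K)$ in both $W$ and $Z$.
An \emph{extension} of $(W,Z)$ is a pair $(S,Z')$ such that $S\subseteq W$ is an independent set of size $t$, $Z'\subseteq Z$ has size at least $\sqrt n$, and no edge joins $S$ to $Z'$.
We first show that it suffices to find extensions.

\begin{lemma}\label{lem:cells}
Suppose that $6Kt\le\sqrt n$ and $\opt\ge n/K$.
Given a procedure that finds an extension of every admissible pair, one can compute a reconfiguration sequence from $\iini$ to $\itar$ of value at least $t$ with at most $n$ calls to the procedure and polynomial additional time.
\end{lemma}

\begin{proof}
We maintain disjoint \emph{cells} $W_1,W_2,\dots$, each of size at least $\sqrt n$.
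With each cell $W_i$, we store an independent set $S_i$ such that no edge joins $S_i$ to $W_i$, and a reconfiguration sequence from $\iini$ to $S_i$ of value at least $t$.

\paragraph{Algorithm.}
\begin{description}
\item[Step 1.] Set $W_1=S_1=\iini$.
\item[Step 2.] If some set $J=W_i\cap\itar$ has size at least $t$, output the stored sequence to $S_i$ followed by $S_i\cup J$, $J$, and $\itar$, and stop.
\item[Step 3.] Let $R$ be the union of the cells and $Z=V(G)\setminus R$.
Call the procedure on $(W_i,Z)$ for each $i$, until it returns an extension $(S,Z')$.
Add the cell $Z'$ with the set $S$, and store the sequence to $S_i$ followed by $S_i\cup S$ and $S$.
Go to Step~2.
\end{description}

\paragraph{Correctness.}
Since $|\iini|\ge n/K\ge\sqrt n\ge t$, the invariant holds after Step~1.
The sets $S_i\cup J$ and $S_i\cup S$ are independent because $J,S\subseteq W_i$.
Thus, Step~3 preserves the invariant, and Step~2 outputs a sequence of value at least $t$.

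It remains to show that some pair $(W_i,Z)$ in Step~3 is admissible.
Let $p=\lceil n/(3K)\rceil$, and note that $2p\le n/K$ as $n\ge6K$.
There are at most $\sqrt n$ cells and Step~2 did not stop, so $|\itar\cap R|<t\sqrt n<p$.
On the other hand, $|\iini\cap R|=|\iini|\ge2p$.
An optimal sequence with single-vertex steps therefore contains a set $I$ with $|I\cap R|=p$.
As $|I|\ge2p$, we also have $|I\cap Z|\ge p$.
Hence, $|Z|\ge n/(3K)$, and $I$ has density at least $1/(3K)$ in both $Z$ and $R$.
The cells partition $R$, so $I$ has density at least $1/(3K)$ in one of them.

\paragraph{Run time.}
Each execution of Step~3 adds a cell.
There are thus at most $\sqrt n$ executions, with at most $\sqrt n$ calls each.
\end{proof}

We now find extensions, using Theorem~\ref{thm:sparse} from the next section.

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Let $q=6t$ and $\beta=(9K^2)^{-(1+\eps/8)\log q}$.
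Assume the two hypotheses of the theorem.
If $c_0$ is large enough, then
\[
\log\frac{6Kt}{\beta}=\Bigl(2+\frac\eps4\Bigr)\log(3K)\log(6t)+\log(6Kt)\le\Bigl(2+\frac\eps2\Bigr)\log K\log t\le\frac{\log n}2 .
\]
That is, $\beta\sqrt n\ge6Kt$.
In particular, Lemma~\ref{lem:cells} applies.

Let $(W,Z)$ be admissible, as witnessed by an independent set $I$.
Define a graph $H$ on $W\times Z$, in which distinct pairs $(w,z)$ and $(w',z')$ are adjacent if $\{w,z,w',z'\}$ is not independent in $G$.
The set $(I\cap W)\times(I\cap Z)$ is independent in $H$ and has density at least $1/(9K^2)$.
Theorem~\ref{thm:sparse}, with parameters $\eps/8$, $9K^2$, and $q$, finds a set $A\subseteq W\times Z$ of edge density at most $1/q$ with $|A|\ge\beta|W||Z|$.

Call a pair in $A$ \emph{light} if it has at most $2|A|/q$ neighbours in $A$.
At least half of the pairs are light.
Two pairs \emph{clash} if they are adjacent or have the same first entry; in particular, a pair clashes with itself.
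Since $\beta|W|\ge q$, we have $|Z|\le|A|/q$.
So a light pair clashes with at most $3|A|/q=|A|/(2t)$ pairs of $A$.
We can therefore repeat the following $t$ times: select a remaining light pair and delete all pairs that clash with it.
At least $|A|/2$ pairs remain at the end.

Let $S$ consist of the first entries of the selected pairs, and let $Z'$ consist of the second entries of the remaining pairs.
Then $S$ is an independent set of size $t$ with no edge to $Z'$, and
\[
|Z'|\ge\frac{|A|}{2|W|}\ge\frac{\beta|Z|}{2}\ge\frac{\beta n}{6K}\ge\sqrt n .
\]
Thus, $(S,Z')$ is an extension.

Every call takes time $n^{O(1)}(Kt)^{O(\log K)}$, whether or not the hypotheses hold.
If they do not hold and some step cannot be carried out, we output $(\iini,\emptyset,\itar)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large, since bounded instances can be solved exactly.
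Let $\ell=\sqrt{\log n}$.
We run Theorem~\ref{thm:tradeoff} for all integers $K,t\in[c_0,2^{\lceil\ell\rceil}]$, run Observation~\ref{obs:one}, and output the best sequence.
This takes time $n^{O(1)}2^{O(\ell^2)}=n^{O(1)}$.

If $\opt\le n/2^{(1-\eps)\ell}$, then Observation~\ref{obs:one} suffices.
Otherwise, let $K_*=n/\opt<2^{(1-\eps)\ell}$, and consider $K=\max\{c_0,\lceil K_*\rceil\}$ and $t=\lceil2^{(1-\eps/2)\ell}/K\rceil$.
For large $n$, we have $t\ge c_0$ and $\log K+\log t\le(1-\eps/4)\ell$.
By the AM--GM inequality,
\[
(4+\eps)\log K\log t\le(1+\eps/4)(1-\eps/4)^2\ell^2\le\log n .
\]
As $K\le c_0K_*$, we obtain a value of at least $t\ge2^{(1-\eps/2)\ell}/(c_0K_*)\ge2^{(1-\eps)\ell}\cdot\opt/n$.
\end{proof}

\section{Finding large sparse sets}\label{sec:sparse}

This section supplies the subroutine used above.

\begin{theorem}\label{thm:sparse}
For every fixed $\eps>0$, there are a constant $q_0$ and a deterministic algorithm with the following properties.
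Given an $N$-vertex graph $H$ and integers $K\ge2$ and $q\ge q_0$, it runs in time $N^{O(1)}(Kq)^{O(\log K)}$.
If $\alpha(H)\ge N/K$, it outputs a set $A\subseteq V(H)$ of edge density at most $1/q$ with
\[
|A|\ge K^{-(1+\eps)\log q}\cdot N .
\]
\end{theorem}

We first record its consequence for \mis.

\begin{corollary}\label{cor:mis}
For every fixed $\eps\in(0,1)$, \mis{} on $N$-vertex graphs can be approximated within a factor of $N/2^{(2-\eps)\sqrt{\log N}}$ in deterministic polynomial time, for all large $N$.
\end{corollary}
\begin{proof}
Let $\ell=\sqrt{\log N}$ and $K_*=N/\alpha(H)$.
If $K_*\ge2^{(2-\eps)\ell}$, one vertex suffices.
Otherwise, let $K=\lceil K_*\rceil+1\le3K_*$ and $q=\lceil2^{(2-\eps/2)\ell}/K\rceil$; we can try all $K,q\le4^{\lceil\ell\rceil}$.
Then $\log K\log q\le(1-\eps/4+o(1))^2\log N$, so Theorem~\ref{thm:sparse} with parameter $\eps/4$ gives a set $A$ with $|A|\ge N^{\Omega(1)}\ge q$.
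The minimum-degree greedy algorithm attains Tur\'an's bound $|A|/(1+\bar d)$, where $\bar d\le|A|/q$ is the average degree of $H[A]$.
It thus finds an independent set of size at least $q/2\ge2^{(2-\eps)\ell}/K_*$.
\end{proof}

\paragraph{Parameters.}
Let $V=V(H)$.
Fix $\eta\le\min\{1/100,\eps/30\}$ such that $1/\eta$ is a positive integer.
Let $k$ be the least odd integer with $4^k\ge q$, and put
\[
\lambda=1+\eta,\qquad \kappa=\lceil(1+28\eta)(2k+1)\rceil,\qquad \rho=\lambda^{-\kappa},\qquad \xi=\frac{\eta}{10K^2},\qquad Q=(Kq\lceil\log2N\rceil)^5 .
\]
We take $q_0$ large in terms of $\eta$.
Since $2k+1<\log q+5$, we then have
\begin{equation}\label{eq:params}
\kappa\le(1+29\eta)\log q\qquad\text{and}\qquad \xi\rho/\lambda\ge\frac1{K^2q}.
\end{equation}
The second bound follows from the first, which gives $\lambda^{\kappa}\le q^{1/50}$.
In particular, $\rho\ge1/Q$.

\subsection{One density increment}

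Let $U\subseteq V$ be nonempty.
A \emph{sparse piece} of $U$ is a subset of edge density at most $1/q$ and size at least $\eta^2|U|/(20K^4)$.
For an integer $s\ge1$, a \emph{rule of order $s$} on $U$ assigns to every $v\in U$ a set $\Gamma(v)\subseteq U$ that is either empty or of size at least $\rho^s|U|$.
Its matrix $P_\Gamma\in[-1,1]^{U\times U}$ is given by
\[
P_\Gamma(v,u)=\lambda^{-s}\one_{\Gamma(v)}(u)-\frac{|\Gamma(v)|}{|U|}.
\]
For any matrix $T$ with column set $U$ and any $C\subseteq V$, we define a function on the rows of $T$ by
\[
T^C(v)=\one_C(v)\cdot\frac1{|U|}\sum_{u\in U}T(v,u)\one_C(u).
\]
The following is immediate from these definitions.

\begin{observation}\label{obs:gain}
If $\Gamma$ has order $s$ and $P_\Gamma^C(v)>0$, then $\Gamma(v)\neq\emptyset$, and the density of $C$ in $\Gamma(v)$ exceeds $\lambda^s$ times its density in $U$.
\end{observation}

The aim of this subsection is the next lemma.

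\begin{lemma}\label{lem:step}
Given $U$, one can compute in time $N^{O(1)}(Kq)^{O(\log K)}$ either a sparse piece of $U$, or a list of rules on $U$ such that
\begin{enumerate}
\item for each $s$, at most $Q^s$ rules have order $s$; and
\item for every independent set $C$ of density at least $1/K$ in $U$, some rule $\Gamma$ in the list, of order $s$ say, satisfies $\E_{v\in U}P_\Gamma^C(v)\ge Q^{-s}$.
\end{enumerate}
\end{lemma}

The rules come from the following refinement of the odd-power argument in~\cite{Lov26}.

\begin{lemma}\label{lem:matrix}
Let $X$ be a rational positive semidefinite matrix indexed by $U$.
Let $r_v$ be the mean of row $v$, and let $\sigma$ be the mean of all entries.
Suppose that $\sigma\ge1/(2K^2)$, that all entries are at most $2$, and that $X(u,v)\le\xi$ for every edge $uv$.
Then one can find, in time polynomial in the size of $X$, $K$, and $q$, either a sparse piece of $U$ or a rule $\Gamma$ of some order $s$ such that $\lambda^s\le4K^2$, $\sum_v|\Gamma(v)|\ge\rho^s|U|^2$, and
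\[
X(v,u)\ge\lambda^sr_v+5\xi\qquad\text{whenever }u\in\Gamma(v).
\]
\end{lemma}

\begin{proof}
For $i\ge0$, let $A_i=\{v\in U: r_v\ge\lambda^{i-1}\sigma\}$.
The mean of the $r_v$ is $\sigma$, so $\sigma\le\sigma/\lambda+\sum_{i\ge0}\lambda^i\sigma|A_i|/|U|$.
As $1-1/\lambda=\eta/\lambda$ and $\sum_{i\ge0}\lambda^{-i}=\lambda/\eta$, there is an $i\ge0$ with
\begin{equation}\label{eq:A}
|A_i|\ge(\eta/\lambda)^2\lambda^{-2i}|U| .
\end{equation}
Let $A=A_i$.
Since $A\ne\emptyset$, we have $\lambda^{i-1}\le2/\sigma\le4K^2$, and so $|A|\ge\eta^2|U|/(20K^4)$.
If $A$ has edge density at most $1/q$, we return it.
Assume from now on that its edge density exceeds $1/q\ge4^{-k}$.

For $u,v\in A$, define
\[
M(u,v)=\frac{\sigma X(u,v)}{r_ur_v}-1 .
\]
The Cauchy--Schwarz inequality for the form $X$, applied to a vector $z$ and the all-ones vector, gives $(z^\top r)^2\le\sigma z^\top Xz$.
Hence, $\sigma X-rr^\top$ is positive semidefinite, and so is $M$.
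By the Schur product theorem, $\E_{u,v\in A}M(u,v)^k\ge0$.
On an edge, $1+M(u,v)\le\xi\lambda^2/\sigma\le\eta/\lambda$, that is, $M(u,v)\le-1/\lambda$.

Let $j_0$ be the largest integer with $\lambda^{j_0}\le6/5$.
Then $j_0-2\ge0.18/\eta-3\ge1/(7\eta)$.
Let $p_j$ be the fraction of pairs in $A\times A$ with $1+M(u,v)\ge\lambda^j$.
Using that $k$ is odd and that $x\le(1+x)^2/4$ for all $x$, we obtain
\[
0\le\E_{u,v\in A}M(u,v)^k\le-4^{-k}\lambda^{-k}+5^{-k}+\sum_{j\ge j_0}p_j4^{-k}\lambda^{2(j+1)k}.
\]
For large $q$, this gives $\sum_{j\ge j_0}p_j\lambda^{2(j+1)k}\ge\lambda^{-k}/2$.
So some $j\ge j_0$ satisfies
\[
p_j\ge\frac{\eta}{2\lambda}\,\lambda^{-j-(2j+3)k}.
\]
Put $s=i+j-2\ge1/(7\eta)$.
By \eqref{eq:A}, the pairs counted by $p_j$ form a fraction of $U\times U$ that is at least
\[
\tfrac12(\eta/\lambda)^5\lambda^{-4i-j-(2j+3)k}\ \ge\ 2\lambda^{-4i-j-(2j+4)k}\ \ge\ 2\lambda^{-(2k+1)(s+4)}\ \ge\ 2\rho^s .
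\]
The first two inequalities hold for large $q$, and the last uses $s+4\le(1+28\eta)s$.

For $v\in A$, let $\Gamma(v)=\{u\in A:1+M(v,u)\ge\lambda^j\}$ if this set has size at least $\rho^s|U|$.
In all other cases, let $\Gamma(v)=\emptyset$.
This discards at most $\rho^s|U|^2$ pairs, so $\sum_v|\Gamma(v)|\ge\rho^s|U|^2$.
For $u\in\Gamma(v)$, we have
\[
2\ge X(v,u)\ge\lambda^jr_ur_v/\sigma\ge\lambda^{s+1}r_v .
\]
Since $r_v\ge\sigma/\lambda$, it follows that $\lambda^s\le4K^2$ and $X(v,u)-\lambda^sr_v\ge\eta\lambda^sr_v\ge\eta\sigma\ge5\xi$.
Only $O(\log K)$ values of $i$ and $j$ need to be examined.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
For matrices indexed by $U$, let $\langle Y,Y'\rangle=\E_{u,v\in U}Y(u,v)Y'(u,v)$.
Put $\gamma_0=\xi/(2|U|^2)$ and $\gamma_s=\xi(\rho/\lambda)^s$ for $s\ge1$.
By \eqref{eq:params}, $\gamma_s\ge(K^2q)^{-s}\ge Q^{-s}$ for $s\ge1$.

\paragraph{Algorithm.}
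We maintain a symmetric matrix $Y$, initially zero.
Each iteration replaces $Y$ by $Y-\gamma L$, where $\gamma>0$ and $L$ is a symmetric matrix with entries in $[-1,1]$.
They are chosen by the first applicable case below.
\begin{description}
\item[Case 1.] Some entry satisfies $Y(u,v)>1+\xi$, or $Y(u,v)>\xi$ for an edge $uv$.
Let $L$ be $1$ at $(u,v)$ and $(v,u)$ and $0$ elsewhere, and let $\gamma=\gamma_0$.
\item[Case 2.] The mean entry of $Y$ is less than $1/(2K^2)$.
Let all entries of $L$ be $-1$, and let $\gamma=\gamma_0$.
\item[Case 3.] The matrix $X=Y+\xi\,\mathrm{Id}$ is not positive semidefinite.
Find $z\in[-1,1]^U$ with $z^\top Yz\le-\xi/2$.
Let $L=-zz^\top$ and $\gamma=\gamma_0$.
\item[Case 4.] Otherwise, Lemma~\ref{lem:matrix} applies to $X$.
If it gives a sparse piece, return it.
If it gives a rule $\Gamma$ of order $s$, add $\Gamma$ to the list, and let $L=(P_\Gamma+P_\Gamma^\top)/2$ and $\gamma=\gamma_s$.
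\end{description}
We return the list as soon as the sum of $\gamma^2$ over all iterations exceeds $1$.

\paragraph{Correctness.}
At most $1+\gamma_s^{-2}\le Q^s$ rules have order $s$, which is the first property.
Suppose that the second property fails for $C$, and let $F(u,v)=\one_C(u)\one_C(v)$.
We claim that $\langle L,Y-F\rangle\ge\gamma$ in every iteration.
In Cases~1--3, this holds because $F$ has entries at most $1$, vanishes on edges, has mean at least $1/K^2$, and is positive semidefinite.
In Case~4, the entries of $Y$ are at least those of $X$ minus $\xi$, and its row means are at most the row means $r_v$ of $X$.
Hence,
\[
\langle L,Y\rangle\ge\frac{\lambda^{-s}}{|U|^2}\sum_{v\in U}\sum_{u\in\Gamma(v)}\bigl(X(v,u)-\xi-\lambda^sr_v\bigr)\ge4\gamma_s .
\]
On the other hand, $\langle L,F\rangle=\E_{v\in U}P_\Gamma^C(v)<Q^{-s}\le\gamma_s$.
This proves the claim.

Since $\langle L,L\rangle\le1$, each iteration decreases $\langle Y-F,Y-F\rangle$ by at least $\gamma^2$.
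This quantity is initially at most $1$, so it would be negative at the end, a contradiction.

\paragraph{Run time.}
Every order satisfies $\lambda^s\le4K^2$, so $\gamma_s\ge(Kq)^{-O(\log K)}$.
The number of iterations is thus at most some $\tau=N^{O(1)}(Kq)^{O(\log K)}$, and the entries of $Y$ lie in $[-\tau,\tau]$.
In Case~3, we find a vector $z$ with $z^\top Xz<0$ and scale it so that $\|z\|_\infty=1$; then $z^\top Yz<-\xi$.
Rounding $z$ towards zero to a fixed dyadic grid of mesh about $\xi/(8N^2\tau)$ keeps $z^\top Yz\le-\xi/2$.
All updates then have a common denominator with $O(\log\tau)$ bits, and each iteration takes time polynomial in $\tau$.
\end{proof}

\subsection{Choosing many samples at once}

An \emph{$m$-sample} of a distribution $\nu$ is the empirical distribution of a sequence of $m$ elements of the support of $\nu$, repetitions allowed.
The next lemma chooses samples for many distributions so that they are accurate on average, simultaneously for all sets $C$.

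\begin{lemma}\label{lem:sample}
Let $S,W\subseteq V$ be nonempty, let $m\ge1$ be an integer, and let $\Lambda\ge1$ and $\omega>0$.
Suppose that each index $b$ in a finite set comes with
\begin{itemize}
\item a weight $w_b\in[0,\omega]$, where $\sum_bw_b\le1$;
\item a distribution $\nu_b$ on $S$; and
\item a list $\mathcal T_b$ of matrices in $[-\Lambda,\Lambda]^{S\times W}$, with weights $w_T\ge0$ such that $\sum_{T\in\mathcal T_b}w_T\le\Lambda$.
\end{itemize}
In time polynomial in $m$ and the size of these rational data, one can deterministically compute an $m$-sample $\mu_b$ of each $\nu_b$ such that, for every $C\subseteq V$,
\[
\sum_bw_b\sum_{T\in\mathcal T_b}w_T\bigl(\mu_b(T^C)-\nu_b(T^C)\bigr)^2\le\Lambda^3\Bigl(\frac1m+2|S|\sqrt\omega\Bigr).
\]
\end{lemma}

\begin{proof}
Equip $\mathbb R^{S\times W}$ with the inner product $\langle F,F'\rangle=\sum_{v\in S}\E_{u\in W}F(v,u)F'(v,u)$, and its tensor square with the induced one.
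For $T\in\mathcal T_b$, define
\[
\Delta_T(v,u)=(\mu_b(v)-\nu_b(v))T(v,u),\qquad
\Psi_b=\sum_{T\in\mathcal T_b}w_T\,\Delta_T\otimes\Delta_T,\qquad \Psi=\sum_bw_b\Psi_b .
\]
With $F_C(v,u)=\one_C(v)\one_C(u)$, the left-hand side of the desired inequality is $\langle\Psi,F_C\otimes F_C\rangle$.
Note that $\|F_C\otimes F_C\|=\|F_C\|^2\le|S|$.
Also, $\|\Delta_T\|^2\le2\Lambda^2$, and hence $\|\Psi_b\|\le2\Lambda^3$.

First, draw the $m$ elements for each $b$ from $\nu_b$, all independently, and let $\bar\Psi=\E\Psi$.
Each $\mu_b(T^C)$ has mean $\nu_b(T^C)$ and variance at most $\Lambda^2/m$, so $\langle\bar\Psi,F_C\otimes F_C\rangle\le\Lambda^3/m$ for every $C$.
As the $\Psi_b$ are independent,
\[
\E\|\Psi-\bar\Psi\|^2\le\sum_bw_b^2\,\E\|\Psi_b\|^2\le4\Lambda^6\omega .
\]
The quantity $\|\Psi-\bar\Psi\|^2$ does not involve $C$.
It is an explicit polynomial of degree at most four in the indicators of the events that a given draw equals a given vertex.
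Its conditional expectations can thus be computed in polynomial time.
Fixing the draws one by one without increasing the conditional expectation, we obtain samples with $\|\Psi-\bar\Psi\|\le2\Lambda^3\sqrt\omega$.
The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The search tree}

We are now in a position to prove Theorem~\ref{thm:sparse}.
Let $d=\lfloor\log_\lambda K\rfloor\ge1$, and let $D$ be the least power of two with $D\ge\max\{d,\log_QN\}$.
For large $q$, we have $d\le Kq$, and therefore
\begin{equation}\label{eq:D}
D^2\le Q\qquad\text{and}\qquad N\le Q^D\le(NQ^d)^2 .
\end{equation}
A \emph{scale} is a power of two in $[1,D]$.
For $1\le s\le d$, let $\bar s$ be the least scale with $\bar s\ge s$, so $\bar s<2s$.
Put $B=Q^{180}$, and $m_g=Q^{30g}$ for each scale $g$.

\paragraph{The tree.}
We build a rooted tree whose root has depth $-D$ and whose nodes have depth at most $d$.
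Each node $a$ carries a nonempty set $W_a\subseteq V$, which is contained in the set of its parent.
Each edge has a positive weight.
If $h$ is a descendant of $a$, then $w(a,h)$ denotes the product of the weights on the path between them.
We write $h_g$ for the ancestor of $h$ at distance $g$.

Initially, the tree is the complete $B$-ary tree with leaves at depth $0$.
All its sets are $V$, all its weights are $1/B$, and its leaves are called \emph{ready}.
The tree grows by \emph{moves}.
A move of order $s$ attaches a complete $B$-ary tree of height $s$ at a ready node $h$, with its root identified with $h$.
All new nodes carry the same subset of $W_h$, of size at least $\rho^s|W_h|$, and the new leaves are ready.
The $B$ new edges at $h$ are the \emph{first edges} of the move, and their weights are given in Step~3 below.
All other new edges have weight $1/B$.

We will use three properties.
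\begin{description}
\item[T1] Every edge has weight at most $1/B$, and the weights of the edges from a node to its children sum to at most $1$.
\item[T2] If $h$ is ready, the orders of the moves that have a first edge on the path from $h_g$ to $h$ sum to at most $g$.
\item[T3] If $h$ is ready, then $|W_h|\ge\rho^g|W_{h_g}|\ge Q^{-g}|W_{h_g}|$.
\end{description}
Property~T2 holds because the only ready nodes created by a move are its leaves, so the path traverses each of these moves completely.
It implies T3.
We check T1 in Step~3.

\paragraph{Algorithm.}
We perform the following steps in each stage $j=0,1,\dots,d$.
At the start of stage $j$, all nodes of depth at most $j$ have been created.

\begin{description}
\item[Step 1 (rules).]
Apply Lemma~\ref{lem:step} to $W_h$ for every ready node $h$ of depth $j$.
If some call returns a sparse piece, output it and stop.
Otherwise, keep for each $h$ its rules of order at most $d-j$.

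For each scale $g<D$, the \emph{$g$-tests} of $h$ are the following matrices in $[-1,1]^{V\times W_h}$:
\begin{itemize}
\item the matrix $P_\Gamma$, extended by zero rows, for each rule $\Gamma$ of $h$ of order at most $g$;
\item the matrix $T(v,u)=\one_{W_{h_{g'}}}(v)$, for each scale $g'<g$.
\end{itemize}
There are at most $Q^{2g}$ of them.
For a test of the second kind, $T^V$ is the indicator of $W_{h_{g'}}$.

\item[Step 2 (samples).]
For $g=D,D/2,\dots,1$, we define a distribution $\mu_b$ with support of size at most $m_g$ for every node $b$ of depth $j-g$.
These distributions are computed afresh in each stage.
For $g=D$, we have $W_b=V$, and we let $\mu_b$ be uniform on $V$.

For $g<D$, consider each node $a$ of depth $j-2g$ separately.
For each descendant $b$ of $a$ at depth $j-g$, let $\nu_b$ be $\mu_a$ conditioned on $W_b$; if $\mu_a(W_b)=0$, let $\nu_b=\mu_a$.
We obtain $m_g$-samples $\mu_b$ of these distributions from Lemma~\ref{lem:sample}, applied with
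\[
S=\operatorname{supp}\mu_a,\qquad W=W_a,\qquad w_b=w(a,b),\qquad \omega=B^{-g},\qquad \Lambda=Q^{2g}.
\]
The list $\mathcal T_b$ consists of the $g$-tests of all ready descendants $h$ of $b$ at depth $j$, each with weight $w(b,h)$.
To view such a test $T$ as a matrix on $S\times W_a$, we restrict its rows to $S$, multiply it by $|W_a|/|W_h|$, and add zero columns.
This does not change $T^C$ on $S$.
The hypotheses of the lemma hold by T1 and T3.

\item[Step 3 (moves).]
Consider every ready node $h$ of depth $j$, every rule $\Gamma$ of $h$, of order $s$ say, and every $v\in W_h$ with $\mu_{h_{\bar s}}(v)>0$ and $\Gamma(v)\ne\emptyset$.
Attach a move of order $s$ with the set $\Gamma(v)$ at $h$, and give each of its first edges the weight $Q^{-2s}\mu_{h_{\bar s}}(v)/B$.
The edges from $h$ to its children have total weight at most $\sum_{s\ge1}Q^sQ^{-2s}\le1$, so T1 is preserved.
\end{description}
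If all stages end without an output, we report failure.

In Step~2, we have $|S|\sqrt\omega\le Q^{60g}Q^{-90g}=1/m_g$.
Lemma~\ref{lem:sample} therefore guarantees, for every scale $g<D$, every node $a$ of depth $j-2g$, and every $C\subseteq V$, that
\begin{equation}\label{eq:accuracy}
\sum_hw(a,h)\sum_T\bigl(\mu_{h_g}(T^C)-\nu_{h_g}(T^C)\bigr)^2\le\frac{3Q^{6g}}{m_g}=3Q^{-24g}.
\end{equation}
Here, $h$ ranges over the ready descendants of $a$ at depth $j$, and $T$ over the $g$-tests of $h$.

\paragraph{Correctness.}
If the algorithm outputs a sparse piece $A$ of $W_h$, then T3, the bound $\lambda^d\le K$, and \eqref{eq:params} give, for large $q$,
\[
|A|\ge\frac{\eta^2}{20K^4}\,\rho^dN\ge\frac{\eta^2}{20K^4}\,K^{-\kappa}N\ge K^{-(1+30\eta)\log q}N ,
\]
as required.
Now let $C$ be an independent set of size at least $N/K$, and suppose for a contradiction that the algorithm reports failure.

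Let $h$ be a ready node of depth $j$.
Whenever we discuss $h$, the distributions are those of stage $j$.
We call $h$ \emph{rich} if $C$ has density at least $\lambda^j/K$ in $W_h$.
For a scale $g<D$, we call $h$ \emph{$g$-faulty} if
\[
\bigl|\mu_{h_g}(T^{C'})-\nu_{h_g}(T^{C'})\bigr|>Q^{-3g}
\]
for some $g$-test $T$ of $h$ and some $C'\in\{C,V\}$.
We call $h$ \emph{faulty} if it is $g$-faulty for some $g$.
Applying \eqref{eq:accuracy} to $C$ and to $V$, we see that every node $a$ of depth $j-2g$ satisfies
\begin{equation}\label{eq:faulty}
\sum_{h}w(a,h)\le6Q^{-18g},
\end{equation}
where the sum is over the $g$-faulty descendants of $a$ at depth $j$.

\begin{claim}\label{clm:progress}
Let $h$ be rich and not faulty.
Then, for some $s$, the moves of order $s$ at $h$ whose leaves are rich have first edges of total weight at least $Q^{-8s}$.
\end{claim}

\begin{proof}
Let $j$ be the depth of $h$.
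By Lemma~\ref{lem:step}, there is a rule $\Gamma$ on $W_h$, of some order $s$, such that $\phi=P_\Gamma^C$ has mean at least $Q^{-s}$ on $W_h$.
We extend $\phi$ by zero outside $W_h$, so that $\phi\le\one_{W_h}$.
By Observation~\ref{obs:gain}, if $\phi(v)>0$, then $C$ has density more than $\lambda^{j+s}/K$ in $\Gamma(v)$.
In particular, $j+s\le d$, so $\Gamma$ is kept in Step~1.

We prove by induction on $g=D,D/2,\dots,\bar s$ that $\mu_{h_g}(W_{h_g})=1$ and
\begin{equation}\label{eq:induction}
\mu_{h_g}(\phi)\ge(g/D)^2Q^{-2g'}\mu_{h_g}(W_{h_{g'}})\qquad\text{for all scales }g'\text{ with }\bar s\le g'\le g .
\end{equation}
For $g=D$, the distribution is uniform on $W_{h_D}=V$.
By T3, $\mu_{h_D}(\phi)\ge Q^{-s}|W_h|/N\ge Q^{-2g'}|W_{h_{g'}}|/N$, as needed.

Suppose that the statement holds for $2g$, where $g\ge\bar s$, and write $\nu=\nu_{h_g}$.
Taking $g'=2g$ shows that $\mu_{h_{2g}}(W_{h_g})\ge\mu_{h_{2g}}(\phi)>0$.
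Thus, $\nu$ is $\mu_{h_{2g}}$ conditioned on $W_{h_g}$, and both $\nu$ and $\mu_{h_g}$ are supported on $W_{h_g}$.
For $g'\le g$, conditioning multiplies the mean of $\phi$ and the probability of $W_{h_{g'}}$ by the same number.
Hence,
\[
\nu(\phi)\ge(2g/D)^2Q^{-2g'}\nu(W_{h_{g'}})\qquad\text{for }\bar s\le g'\le g .
\]
The case $g'=g$ and \eqref{eq:D} give $\nu(\phi)\ge4Q^{-3g}$.
Also, $\nu(W_{h_{g'}})\ge\nu(\phi)$.
As $h$ is not $g$-faulty, it follows that $\mu_{h_g}(\phi)\ge\nu(\phi)/2$, and that $\mu_{h_g}(W_{h_{g'}})\le2\nu(W_{h_{g'}})$ for $\bar s\le g'<g$.
The latter inequality is trivial for $g'=g$.
Combining these bounds proves \eqref{eq:induction} for $g$.

Taking $g=g'=\bar s$ gives $\mu_{h_{\bar s}}(\phi)\ge Q^{-3\bar s}\ge Q^{-6s}$.
Since $\phi\le1$, the vertices $v$ with $\phi(v)>0$ have probability at least $Q^{-6s}$ under $\mu_{h_{\bar s}}$.
Each of them in the support gives a move with rich leaves, and the first edges of these moves have total weight at least $Q^{-2s}Q^{-6s}$.
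\end{proof}

Consider the following random walk down from the root.
At a node that is not ready, go to a uniformly random child.
At a faulty ready node, stop.
At a rich ready node that is not faulty, fix an order $s$ as in Claim~\ref{clm:progress}, and follow one of the first edges given by the claim, with probability proportional to its weight.
All nodes of depth $0$ are rich, so every ready node on the walk is rich.
The tree is finite, so the walk stops at a faulty node with probability $1$.

On the other hand, the walk follows a first edge of a move of order $s$ with probability at most $Q^{8s}$ times its weight.
It follows any other edge with probability equal to its weight.
Both statements are conditional on having reached the upper end of the edge.
By T2, given that the walk visits a node $a$, it visits a ready descendant $h$ at distance $2g$ with probability at most $Q^{16g}w(a,h)$.
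The walk visits at most one node $a$ of depth $j-2g$.
So, by \eqref{eq:faulty}, it visits a $g$-faulty node of depth $j$ with probability at most $6Q^{-2g}$.
Summing over $j$ and $g$, it visits a faulty node with probability at most $12(d+1)Q^{-2}<1$.
This is the desired contradiction.

\paragraph{Run time.}
The moves of order $s$ at one ready node have at most $Q^sm_{\bar s}B^s\le(Q^{61}B)^s$ leaves in total.
There are at most $2^j$ sequences of orders with sum $j$, so at most $B^D(2Q^{61}B)^j$ ready nodes have depth $j$.
Every node is ready or has a ready descendant, and so the tree has $Q^{O(D)}$ nodes.
All weights and probabilities have $O(D\log Q)$ bits, and $m_g\le Q^{30D}$.
By Lemmas~\ref{lem:step} and~\ref{lem:sample} and \eqref{eq:D}, the total time is $(NQ^d)^{O(1)}$.
Finally, $d=O(\log K)$, and
\[
(\log2N)^{\log K}\le K^{\log K}\cdot2^{(\log\log2N)^2}\le K^{\log K}N^{O(1)} .
\]
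The time is therefore $N^{O(1)}(Kq)^{O(\log K)}$, which completes the proof of Theorem~\ref{thm:sparse}.\qed

\section{Equivalence with \textsc{Maximum Independent Set}}\label{sec:blackbox}

In this section, we show that any algorithm for \mis{} can replace Theorem~\ref{thm:sparse} in the search for extensions.

\begin{theorem}\label{thm:blackbox}
Let $\mathcal A$ be an algorithm that, on every $m$-vertex graph, finds an $(m/f(m))$-factor approximation for \mis{} with probability at least $1/2$, where $1\le f(m)\le m$.
There is a randomised polynomial-time algorithm with oracle access to $\mathcal A$ that, with probability at least $2/3$, approximates \mmisr{} within a factor of
\[
O\biggl(n\cdot\Bigl(\frac{\log n}{f(\lfloor n^{1/5}\rfloor)}\Bigr)^{1/3}\biggr).
\]
\end{theorem}

An independent set returned by $\mathcal A$ is far smaller than a cell.
We bridge this gap with a union bound in the style of Occam's razor~\cite{BEHW87}: a small set with many non-neighbours in a random sample of $Z$ has many non-neighbours in $Z$ itself.

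\begin{proof}
Assume that $n$ is large.
Let $m=\lfloor n^{1/5}\rfloor$ and $t=\lfloor(f(m)/(36\log n))^{1/3}\rfloor\le n^{1/15}$.
The algorithm can try all values of $t$, so it need not know $f$.
If $t\le1$ or $\opt<n/t$, then Observation~\ref{obs:one} suffices.
Otherwise, we apply Lemma~\ref{lem:cells} with $K=t$ to obtain a sequence of value at least $t$, which is an $(n/t)$-factor approximation.

\paragraph{Reduction.}
Let $(W,Z)$ be admissible, as witnessed by $I$.
Draw $m$ pairs $(w_i,z_i)$ independently and uniformly from $W\times Z$.
Form the graph on $\{1,\dots,m\}$ in which distinct $i$ and $j$ are adjacent if $\{w_i,z_i,w_j,z_j\}$ is not independent in $G$, and let $J$ be the output of $\mathcal A$ on this graph.
Let $S$ consist of $t$ distinct vertices $w_i$ with $i\in J$, if there are that many.
Let $Z'$ be the set of all vertices of $Z$ with no neighbour in $S$.

\paragraph{Correctness.}
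Each of the following events has probability $1-o(1)$.
\begin{enumerate}
\item The $w_i$ are distinct.
This holds because $m^2=o(|W|)$.
\item At least $m/(18t^2)$ indices $i$ satisfy $w_i,z_i\in I$.
Their number is binomial with mean at least $m/(9t^2)\ge4t\log n$, so Chebyshev's inequality applies.
\item Every $t$-subset of $W$ with fewer than $|Z|/(2m)$ non-neighbours in $Z$ has no edge to $z_i$ for fewer than $r=\lceil2t\log n\rceil$ indices $i$.
A union bound shows that this fails with probability at most $n^t\binom mr(2m)^{-r}\le n^{-t}$.
\end{enumerate}
With probability at least $1/3$, all three events occur and $\mathcal A$ succeeds.
In that case, $|J|\ge f(m)/(18t^2)\ge2t\log n$, and the set $\{w_i,z_i:i\in J\}$ is independent in $G$.
Hence, $S$ exists, is independent, and has no edge to $z_i$ for any $i\in J$.
By the third event,
\[
|Z'|\ge\frac{|Z|}{2m}\ge\frac{n}{6tm}\ge\sqrt n ,
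\]
so $(S,Z')$ is an extension.
Extensions can be recognised in polynomial time.
With $O(\log n)$ repetitions per call, all calls on admissible pairs succeed with probability at least $2/3$.
\end{proof}

\begin{corollary}\label{cor:equiv}
Let $a\in(0,1)$.
Then \mmisr{} has a randomised polynomial-time $n/2^{\Omega((\log n)^a)}$-factor approximation if and only if \mis{} does.
\end{corollary}

\begin{proof}
One direction is Theorem~\ref{thm:blackbox}.
For the other, we use the reduction of Ito et al.~\cite{Ito11}; see also~\cite[Observation~3.1]{HOST26}.
Given an $n$-vertex graph $G$, add a disjoint copy of $K_{n,n}$ and take its two sides as $\iini$ and $\itar$.
Passing through a maximum independent set of $G$ gives $\opt\ge\alpha(G)$.
Conversely, an independent set meeting one side and an independent set meeting the other are incomparable.
Every reconfiguration sequence therefore contains a set that lies inside $G$, and the size of this set is at least the value of the sequence.
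The new graph has $3n$ vertices, so a factor of the stated form is preserved.
\end{proof}

\end{document}
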